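# Two-dimensional hyperbolic liquid crystal elastomers: global regularity, scattering, and a sharp constitutive dichotomy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We settle the small-data problem for the inviscid liquid crystal elastomer system of Hao, Huang and Jiang in two dimensions, for every inertial constant and every isotropic stored energy $\frac12\Phi(|F|^2-2)$. If $\Phi''(0)=0$, which includes their neo-Hookean model, small localized solutions are global and scatter to free shear and director waves. If $\Phi''(0)\ne0$, there are arbitrarily small compactly supported data whose solutions break down in finite time. The second result already holds in pure elastodynamics.

## 1. Introduction

Without dissipation, and with a general isotropic stored energy, the planar version of the model of [HHJ] is

$$
\begin{aligned}
&D_t\mathbf v+\nabla\pi=\operatorname{div}\big(\Phi'(|F|^2-2)FF^T\big)-\operatorname{div}(\nabla d\odot\nabla d),\qquad \operatorname{div}\mathbf v=0,\\
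&D_tF=\nabla\mathbf v\,F,\qquad \rho D_t^2d-\Delta d=(|\nabla d|^2-\rho|D_td|^2)d .
\end{aligned}\tag{1.1}
$$

Here $D_t=\partial_t+\mathbf v\cdot\nabla$, $F$ is the gradient of an area-preserving deformation, $d\in\mathbb S^2$ is the director, and $\rho>0$.

Every smooth isotropic, frame-indifferent energy on $\{\det F=1\}$ has the form $\frac12\Phi(|F|^2-2)$. We assume a positive shear modulus and normalize $\Phi(0)=0$, $\Phi'(0)=1$. The neo-Hookean case is $\Phi(s)=s$. Shear waves have speed $1$ and director waves have speed $\rho^{-1/2}$.

### Previous results

* Hao, Huang and Jiang [HHJ] proved small-data global existence in three dimensions for $\rho=1$ and the neo-Hookean energy. I know of no global result for the coupled system in two dimensions, where waves decay only like $t^{-1/2}$.
* For constant $d$, (1.1) is incompressible elastodynamics. Sideris and Thomases [ST] proved small-data global existence in three dimensions. In two dimensions, Lei, Sideris and Zhou [LSZ] obtained a lifespan of at least $e^{c/\varepsilon}$ for general isotropic energies. Lei [L] and Wang [W1] proved global existence in the neo-Hookean case; see also [C]. The introductions of [L] and [W1] state that similar arguments should cover all isotropic energies.
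* For the planar hyperbolic liquid crystal system with viscosity and without elasticity, which has a single wave speed, almost global existence is due to [HJZ] and global existence to [W2].
* For local planar wave systems with null conditions, see [A, HK, H]. These results do not cover a nonlocal pressure.

### New results

Write the deformation as $y(t,x)=x+Y(t,x)$, and set
$$d(t,y(t,x))=\big(\phi,\sqrt{1-|\phi|^2}\big),\qquad u=(Y,\phi)\in\mathbb R^2\times\mathbb R^2 .$$
We prescribe $(u,u_t)=(u_0,u_1)$ at $t=1$. The data are *compatible* if $\det(I+\nabla Y_0)=1$ and the Eulerian velocity is divergence free. Put
$$\|f\|_{(k)}=\sum_{|\alpha|\le k}\|\langle x\rangle^{|\alpha|}\nabla^\alpha f\|_2,$$
and let $\mathcal H$ be the space on which all these norms are finite.

**Theorem 1.** *Let $\rho>0$ and $\Phi''(0)=0$. There are an even integer $N=N(\rho)$ and constants $\varepsilon_*,C>0$ with the following property. If $u_0,u_1\in\mathcal H$ are compatible and*
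$$\varepsilon_0:=\|u_0\|_{(N+4)}+\|\langle x\rangle u_1\|_{(N+4)}\le\varepsilon_*,$$
*then (1.1) has a unique global smooth solution, and*
$$\|\nabla_{t,x}u(t)\|_{H^{N/2}}+t^{1/2}\|\nabla_{t,x}u(t)\|_{W^{N/2,\infty}}\le C\varepsilon_0 .$$
*There is $u^+=(Y^+,\phi^+)$ with $Y^+_{tt}=\Delta Y^+$, $\operatorname{div}Y^+=0$ and $\rho\phi^+_{tt}=\Delta\phi^+$ such that*
$$\|\nabla_{t,x}(u-u^+)(t)\|_{H^{N/2}}\le C\varepsilon_0^2\,t^{-1/8}.$$

**Theorem 2.** *Let $\rho>0$ and $\Phi''(0)\neq0$. There are $K>0$ and compatible rotation-equivariant data with $\phi_0=\phi_1=0$, supported in a fixed disc and of size $O(\varepsilon)$ in every $C^k$, with the following property. For small $\varepsilon$, no smooth equivariant solution with constant director exists for a time $e^{K/\varepsilon^2}$. In particular, the local solution of Proposition 3 has lifespan at most $e^{K/\varepsilon^2}$.*

Thus **small-data global regularity holds if and only if $\Phi''(0)=0$**. In particular, the extension to all isotropic materials anticipated in [L, W1] is false.

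Smallness is also needed. For an equivariant wave map $d$, the field $\operatorname{div}(\nabla d\odot\nabla d)$ is radial and hence a gradient, so $(\mathbf v,F,d)=(0,I,d)$ solves (1.1). Large equivariant wave maps can blow up [RS].

### Method

In Lagrangian variables every quadratic term is a Poisson bracket, which is a null form for both speeds. The difficulty is the top-order energy. The coupling is quasilinear, so we need one multiplier for all components. But Alinhac's ghost weight [A] for the slow cone has no good sign on fast waves.

We use a ghost weight only at the fast cone. At the slow cone we use an almost null multiplier, modelled on Morawetz's scaling multiplier [M]. The resulting energy is degenerate and may grow like $t^A$, but $A$ is independent of the number of vector fields. A descent in the number of vector fields, in the spirit of [Ch], then removes the growth.

We also use the Klainerman–Sideris inequality [KS] and, for the pressure, ideas from [LSZ, L]. The proof of Theorem 2 follows the characteristic method of Lax [Lax] and John [J].

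## 2. Lagrangian form and local theory

Let $\{f,g\}=\partial_1f\,\partial_2g-\partial_2f\,\partial_1g$. For vector fields put $[f,g]=\{f^1,g^2\}+\{g^1,f^2\}$. Since $\det\nabla y=1$,
$$\nabla_yf=(\{f,y^2\},\{y^1,f\}),\qquad \Delta_yf=\{y^i,\{y^i,f\}\},\qquad \operatorname{div}_yf=[y,f].$$
Repeated indices are summed.

The metric of $\mathbb S^2$ is $h_{jk}=\delta_{jk}+\phi^j\phi^k/(1-|\phi|^2)$. Define
$$\mathcal W(H)=\tfrac12(\Phi-\mathrm{id})(|H|^2-2\det H).$$
On $\{\det F=1\}$ the stored energy equals $\frac12|F|^2-1+\mathcal W(F-I)$. We always have $\mathcal W=O(|H|^4)$, and $\mathcal W=O(|H|^6)$ if $\Phi''(0)=0$.

A direct computation gives
$$\{\phi^j,h_{jk}\{\phi^k,y\}\}=\nabla_y|\nabla_yd|^2-\operatorname{div}_y(\nabla_yd\odot\nabla_yd).$$
After redefining the pressure, (1.1) therefore becomes

$$
\begin{aligned}
Y_{tt}-\Delta Y+\nabla_yp&=\operatorname{div}\mathcal W'(\nabla Y)+\{\phi^j,h_{jk}\{\phi^k,y\}\},\\
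\rho\phi_{tt}-\{y^i,\{y^i,\phi\}\}&=-\Big(\rho|\phi_t|_h^2-\sum_i|\{y^i,\phi\}|_h^2\Big)\phi,\\
\operatorname{div}Y&=-\{Y^1,Y^2\}.
\end{aligned}\tag{2.1}
$$

The Lagrangian of this constrained system is
$$\mathcal L=\tfrac12|Y_t|^2-\tfrac12|\nabla Y|^2-\mathcal W(\nabla Y)+\tfrac\rho2|\phi_t|_h^2-\tfrac12\sum_i|\{y^i,\phi\}|_h^2 .$$

**Proposition 3.** *There is $\delta_0>0$ such that compatible data in $\mathcal H$ with $\|(\phi,\nabla_{t,x}u)\|_\infty<\delta_0$ have a unique local solution with $u,\nabla p\in C^\infty_t\mathcal H$. It continues as long as this norm is at most $\delta_0/2$ and $\|\langle x\rangle\nabla(\phi,\nabla_{t,x}u)\|_\infty$ stays bounded.*

*Proof.* In Eulerian variables put $m=D_td$, $G_i=\partial_id$ and $\widetilde W(F)=\frac12|F|^2+\mathcal W(F-I)$. The equations are
$$D_t\mathbf v_i+\partial_i\tilde\pi=F_{jk}\partial_j\widetilde W_{F_{ik}}-G_i\cdot\partial_jG_j,\qquad D_tF=\nabla\mathbf vF,\qquad D_td=m,$$
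$$\rho D_tm=\partial_jG_j+(|G|^2-\rho|m|^2)d,\qquad D_tG_j=\partial_jm-G_i\partial_j\mathbf v_i .$$
They are symmetrized by $\widetilde W''(F)>0$ on the $F$ block and by the identity on the other equations. The Leray projection acts only on $\mathbf v$, so it does not affect the energy estimate.

The standard Friedrichs mollifier construction [T, Chs. 16–17] applies in the norms $\|\cdot\|_{(k)}$. Indeed, these are the Sobolev norms generated by $\Lambda=(\nabla,x^\perp\cdot\nabla,x\cdot\nabla)$. With rotations acting as Lie derivatives, these fields commute with the Leray projection. Their commutators with $\nabla$ are constant combinations of $\nabla$, and their commutators with radial mollifiers are uniformly bounded multipliers. The Gagliardo–Nirenberg and Moser inequalities hold for $\Lambda$ by the usual integration by parts.

The resulting estimate is linear in the highest norm, with a coefficient controlled by the sup norms of the unknowns and their first $\Lambda$ derivatives. This gives existence and the continuation criterion. The $L^2$ estimate for differences gives uniqueness.

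The quantities $G-\nabla d$, $|d|^2-1$ and $F\circ y-\nabla y$ solve linear homogeneous equations, so they remain zero. Finally, the flow of $\mathbf v\in C_t\mathcal H$ preserves $\mathcal H$, by the chain rule. ∎

If the stored energy has positive Hessian along $\{\det F=1\}$, as for $\Phi(s)=s+s^2$, the same argument gives uniqueness at every amplitude.

In Sections 3–6 we assume $\Phi''(0)=0$. Implicit constants may depend on $N,\rho,\Phi$ unless stated otherwise.

## 3. Vector fields and null terms

Let $r=|x|$, $\omega=x/r$, $\partial=(\partial_t,\nabla)$, $\Omega=x^\perp\cdot\nabla$, $S=t\partial_t+r\partial_r$ and $\nabla_\theta=r^{-1}\Omega$. We write $Z^a$ for a word of length $|a|$ in $Z\in\{\partial_t,\partial_1,\partial_2,\Omega,S\}$. In a word applied to the vector $Y$, the letter $\Omega$ acts as $\Omega Y-Y^\perp$.

A *field of order $k$* is a scalar component $v$ of $Z^au$ with $|a|=k$. Its speed $c_v$ is $1$ for components of $Y$ and $\rho^{-1/2}$ for components of $\phi$. Let $c_-\le c_+$ be the two speeds. Set
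$$\Box v=c_v^{-2}v_{tt}-\Delta v,\qquad \sigma_v=\min(\langle r-c_vt\rangle,t),\qquad \bar\partial v=(v_t+c_vv_r,\nabla_\theta v).$$
Note that $\langle r\rangle\sigma_v\gtrsim t$, and that $\sigma_v\approx t$ in the *interior* $\mathcal I=\{r\le c_-t/2\}$.

For fields of equal speed let $Q(v,w)=c_v^{-2}v_tw_t-\nabla v\cdot\nabla w$. The symbol $B$ denotes either $Q$ or the bracket. From $t(v_t+cv_r)=Sv+(ct-r)v_r$ and $\{v,w\}=v_r\nabla_\theta w-w_r\nabla_\theta v$ we get

$$|\bar\partial v|\lesssim t^{-1}(|Zv|+\sigma_v|\partial v|),\qquad |B(v,w)|\lesssim|\bar\partial v||\partial w|+|\partial v||\bar\partial w|,\tag{3.1}$$

$$|B(v,w)|\lesssim t^{-1}\big(|Zv||\partial w|+|\partial v||Zw|+\min(\sigma_v,\sigma_w)|\partial v||\partial w|\big).\tag{3.2}$$

For the bracket, $\bar\partial$ may be replaced by $\nabla_\theta$ in (3.1).

A *null term of order $k$* is an expression of one of the following types. The orders of the fields $v,w,v_j$ add up to at most $k$, and $G$ is smooth.

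* **(I)** A constant times $B(\partial v,w)$.
* **(II)** $G(\phi,\nabla u)\,s_1\cdots s_n$ times $B(v,w)$ or $B(\partial v,w)$, where $n\ge1$ and $s_j\in\{v_j,\partial v_j\}$.
* **(III)** $G(\nabla Y)\,\partial v_1\cdots\partial v_n\,\partial^2v$, where $n\ge4$.

Expand $y=x+Y$ in (2.1) and use $h=I+O(|\phi|^2)$. Every nonlinear term that does not involve $p$ is then a sum of null terms of order $0$.

Both forms $B$ obey the Leibniz rule under $Z$, with an extra term $-2B$ for $S$. Also $\Box S=(S+2)\Box$. Hence

$$
\begin{aligned}
\Box Z^au+(\nabla p_a,0)&=\sum(\text{null terms of order }|a|)+\sum_{|b|+|b'|\le|a|}\{Z^bp,Z^{b'}Y\},\\
\operatorname{div}Z^aY&=\sum_{|b|+|b'|\le|a|}\{Z^bY,Z^{b'}Y\}.
\end{aligned}\tag{3.3}
$$

Constants and component indices are suppressed, and $p_a$ is $Z^ap$ with $S$ replaced by $S+1$.

Put $n_k=\sum_{|a|\le k}(|\Box Z^au|+|\nabla Z^ap|)$.

**Lemma 4.** *For $q\in\{6/5,2\}$, with a finite sum over null terms $\mathcal N$ of order $k$,*
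$$\|n_k\|_q\lesssim\sum\|\mathcal N\|_q+\sum_{j+|b|\le k}\|n_j\nabla Z^bY\|_q .\tag{3.4}$$

*Proof.* For fields of speed $1$,
$$\Box\{v,w\}=\{\Box v,w\}+\{v,\Box w\}+2\partial_2Q(\partial_1v,w)-2\partial_1Q(\partial_2v,w).\tag{3.5}$$
Moreover $\{f,w\}$ is the divergence of a vector of length $|f||\nabla w|$.

Take the divergence of the $Y$ equation in (3.3) and use the second line of (3.3). This gives $\Delta p_a=\operatorname{div}\mathbf g$, where $\|\mathbf g\|_q$ is bounded by the right side of (3.4). The Calderón–Zygmund inequality bounds $\nabla p_a$, and (3.3) then bounds $\Box Z^au$. ∎

## 4. Estimates that lose vector fields

Summing over fields $v$ of order at most $k$, define
$$f_k(t)=\sum_v\big(\|\partial v\|_{L^2\cap\dot H^{-2/3}}+\|\sigma_v\partial^2v\|_2\big).$$

**Lemma 5.** *Let $v$ have order at most $k$, and put $\sigma=\sigma_v$ and $r_*=r+\sqrt t$. Then*

$$\|\sigma\partial^2v\|_2\lesssim\|\partial Z^{\le1}v\|_2+t\|\Box v\|_2,\tag{4.1}$$

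$$r_*^{1/2}|v|+r_*^{1/2}\sigma^{1/2}|\partial v|+\langle r\rangle^{1/2}\sigma|\partial^2v|\lesssim f_{k+2},\tag{4.2}$$

$$\|v\|_3+t^{-1/10}\|\sigma^{1/2}\partial v\|_2+t^{-1/4}\|\sigma\partial v\|_8\lesssim f_k .\tag{4.3}$$

*Proof.* For (4.1) we follow [KS] and rescale to $c_v=1$. We have
$$t^2v_{tt}-r^2v_{rr}=t(\partial_tSv-v_t)-r(\partial_rSv-v_r),\qquad r|\Delta v-v_{rr}|\lesssim|\nabla Z^{\le1}v|.$$
Therefore $|t-r||\Delta v|\lesssim|\partial Z^{\le1}v|+t|\Box v|$. This controls $\sigma\Delta v$ and $\sigma v_{tt}$. Since $|\nabla\sigma|\le1$, integration by parts controls $\sigma\nabla^2v$.

For $\nabla v_t$, use $t\nabla v_t=\nabla Sv-\nabla v-(x\cdot\nabla)\nabla v$ when $r\le t$. When $r\ge t$, use $rv_{tr}=\partial_tSv-v_t-tv_{tt}$ and $r\nabla_\theta v_t=\partial_t\Omega v$.

For (4.2), integration along rays gives
$$\sup_r\ r\!\int_{\mathbb S^1}|g(r\omega)|^2d\omega\le2\int|g||g_r|\,dx\le2\|g\|_2\|\nabla g\|_2.\tag{4.4}$$
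Apply this to $\sigma^{1/2}\partial v$, to $\sigma\partial^2v$, and to each Littlewood–Paley piece $v_\lambda$. The pieces can be summed because $\sum_\lambda\lambda^{1/2}\|v_\lambda\|_2\lesssim\|v\|_{\dot H^{1/3}\cap\dot H^1}$.

Sobolev's inequality on $\mathbb S^1$ now gives (4.2) for $r\ge\sqrt t$. Together with Sobolev's inequality on the unit disc, it gives the bound on $\partial^2v$ everywhere. For $r\le\sqrt t$ we have $\sigma\approx t$, and integrating inward from $r=\sqrt t$ gives $|\partial v|\lesssim t^{-3/4}f_{k+2}$ and then $|v|\lesssim t^{-1/4}f_{k+2}$.

In (4.3), the first bound is $\dot H^{1/3}\subset L^3$. The last follows from $\|g\|_8\lesssim\|g\|_2^{1/4}\|\nabla g\|_2^{3/4}$. For the middle bound,
$$\|\sigma^{1/2}\partial v\|_2^2\le\|\partial v\|_{\dot H^{-2/3}}\|\sigma\partial v\|_2^{1/3}\|\nabla(\sigma\partial v)\|_2^{2/3}\lesssim f_k^{5/3}t^{1/6}\|\sigma^{1/2}\partial v\|_2^{1/3}.\qquad∎$$

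Let $N$ be a large even integer. We make the **bootstrap assumption**
$$f_{N/2+5}(t)\le\varepsilon\quad\text{on }[1,T],\tag{4.5}$$
with $\varepsilon$ small depending on $N$. Call a field *low* if its order is at most $N/2+2$. Low fields satisfy (4.2) and (4.3) with right side $\varepsilon$. In particular $|\partial v|+|\partial^2v|\lesssim\varepsilon t^{-1/2}$.

In a null term of order at most $N$, all fields but one have order at most $N/2$.

**Lemma 6.** *For $k\le N-1$,*
$$\|n_k\|_{L^2\cap L^{6/5}}\lesssim\varepsilon t^{-9/8}f_{k+3}.\tag{4.6}$$
*Moreover,*
$$\|n_{N/2}\|_3+\|\langle r\rangle^{1/2}n_{N/2}\|_\infty\lesssim\varepsilon^2t^{-9/8}.\tag{4.7}$$

*Proof.* We estimate the null terms, omitting the factor $\varepsilon f_{k+3}$.

*Type (I).* By (3.2),
$$|B(\partial v,w)|\lesssim t^{-1}\big(|\partial Z^{\le1}v|+\sigma_v|\partial^2v|\big)|\partial w|+t^{-1}\,\sigma_v|\partial^2v|\cdot\sigma_v^{-1}|Zw|.$$
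The first term is $O(t^{-1})$ in $L^1$ and $O(t^{-3/2})$ in $L^2$. It is therefore $O(t^{-7/6})$ in $L^{6/5}$.

For the second term, $\sigma_v^{-1}\langle r\rangle^{-1/2}$ is $O(t^{-1/2})$ in $L^\infty$ and $O(t^{-1/6})$ in $L^3$. This gives the same $L^2$ and $L^{6/5}$ bounds.

*Type (II).* The factors $s_j$ are bounded in $L^3\cap L^\infty$, so it suffices to estimate $B$ in $L^2$. We have just done this for $B(\partial v,w)$. By (3.2), (4.2) and (4.3),
$$\|B(v,w)\|_2\lesssim t^{-5/4}+t^{-1}\|\sigma_v^{1/2}\partial v\|_\infty\|\sigma_w^{1/2}\partial w\|_2\lesssim t^{-23/20}.$$

*Type (III).* These terms are $O(t^{-3/2})$ in $L^1\cap L^2$.

If $k\le N/2+2$, the last sum in (3.4) is $O(\varepsilon\|n_k\|_q)$ and is absorbed. This proves (4.6) for such $k$. Sobolev's inequality and (4.4) then give (4.7).

For larger $k$, absorb the terms with $|b|\le N/2$ and apply (4.7) to the others. ∎

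## 5. Polynomial growth at top order

### 5.1 Norms

Call a field *fast* if its speed is $c_+$, and *slow* otherwise. If $c_-<c_+$, put $\delta=\frac18\min(c_-,c_+-c_-)$ and
$$\mathcal S=\{|r/t-c_-|\le\delta\},\qquad \mathcal S'=\{|r/t-c_-|\le2\delta\}.$$
Choose a smooth cutoff $\chi=\chi(r/t)\in[0,1]$ equal to $1$ on $\mathcal S$ and supported in $\mathcal S'$. If $c_-=c_+$, take $\mathcal S=\mathcal S'=\emptyset$ and $\chi=0$.

Let $\mu_z=\sigma_z/t$ for slow fields and $\mu_z=1$ for fast fields. Then $\mu_z\ge1/t$ everywhere and $\mu_z\approx1$ off $\mathcal S$. Define
$$e[z]=\mu_z|\partial z|^2+|\bar\partial z|^2+t^{-2}z^2,$$
$$\mathcal E^2=\sum_{\operatorname{ord}z=N}\int e[z]+\sum_{\operatorname{ord}z<N}\int\big(|\partial z|^2+t^{-2}z^2\big),$$
$$\mathcal F^2=\sum_{\operatorname{ord}z\le N}\Big\|\frac{\bar\partial z}{\langle r-c_+t\rangle}\Big\|_2^2+\sum_{\operatorname{ord}z<N}\Big\|\frac{\bar\partial z}{\langle r-c_zt\rangle}\Big\|_2^2,\qquad \mathcal B=t^{-1}\mathcal E+t^{-1/2}\mathcal F .$$
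Every field of order at most $N$ satisfies
$$t^{-1/2}\|\partial z\|_2+\|\partial z\|_{L^2(\mathcal S^c)}+\|\bar\partial z\|_2+t^{-1}\|z\|_2\lesssim\mathcal E.\tag{5.1}$$
If $z$ is fast or has order less than $N$, then also $\|\partial z\|_2\lesssim\mathcal E$.

**Proposition 7.** *There is $A$, depending only on $\rho$ and not on $N$, such that (4.5) with $\varepsilon$ sufficiently small implies $\mathcal E(t)\lesssim t^A\mathcal E(1)$.*

The proof occupies the rest of this section.

### 5.2 Remainders

Call a null term of order $N$ *regular* if no field of order $N$ is differentiated twice and, in type (I), no field of order $N$ occurs at all. Null terms of order $N-1$ are regular.

**Lemma 8.** *For every regular null term $\mathcal N$,*
$$\|\mathcal N\|_2+\|n_{N-1}\|_2+\sum_{j<N,\ j+|b|\le N}\|n_j\nabla Z^bY\|_2\lesssim\varepsilon\mathcal B.$$

*Proof.* By (3.4) and absorption, it suffices to bound the first and third terms by $\varepsilon(\mathcal B+\|n_{N-1}\|_2)$.

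For the third term this is immediate when $|b|\le N/2$. Otherwise use (4.7) and $\|\langle r\rangle^{-1/2}\nabla Z^bY\|_2\lesssim\mathcal E$, which follows from (5.1).

Now let $z$ be a field of highest order in $\mathcal N$. Below, $v$ and $w$ are low.

*Type (I), $B(\partial z,v)$.* By (3.2) and (4.2),
$$|B(\partial z,v)|\lesssim\varepsilon t^{-3/2}\big(|\partial Z^{\le1}z|+\sigma_z|\partial^2z|\big).$$
By (4.1) and (5.1), its $L^2$ norm is $\lesssim\varepsilon t^{-1}\mathcal E+\varepsilon t^{-1/2}\|n_{N-1}\|_2$.

*Type (I), $B(\partial v,z)$.* By (3.1) and (4.2),
$$|\bar\partial\partial v|\lesssim\varepsilon t^{-1},\qquad|\partial^2v|\lesssim\varepsilon t^{-1}+\varepsilon t^{-1/2}\langle r-c_vt\rangle^{-1}.\tag{5.2}$$
Since $z$ has order less than $N$, (3.1) gives the bound $\varepsilon\mathcal B$ whenever $c_v\in\{c_z,c_+\}$.

In the remaining case $v$ is slow, $z$ is fast, and $B$ is a bracket. Then (4.4) gives
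$$\|\langle r-c_-t\rangle^{-1}\nabla_\theta z\|_{L^2(\mathcal S)}^2\lesssim t^{-2}\|\Omega z\|_2\|\nabla\Omega z\|_2\lesssim t^{-1}\mathcal E^2 .$$
Off $\mathcal S$ the weight is $O(1/t)$. The bound $\varepsilon\mathcal B$ follows again.

*Type (II), with $z$ inside $B$.* After absorbing a derivative into a field if necessary, the null form is $B(z,v)$ with $z$ of order at most $N$.

In $\mathcal I$ we have $|s_1||\partial v|\lesssim\varepsilon^2t^{-1/4}t^{-3/4}$. Outside $\mathcal I$ we have $|s_1|+|\partial v|\lesssim\varepsilon t^{-1/2}$ and $|\bar\partial v|\lesssim\varepsilon t^{-1}$. In both regions (3.1) and (5.1) give the bound $\varepsilon^2t^{-1}\mathcal E$.

*Type (II), with $z$ among the $s_j$.* Outside $\mathcal I$, (3.2) gives $|B(v,w)|\lesssim\varepsilon^2t^{-2}$, which suffices.

In $\mathcal I$, (4.2) and (4.3) give $\|B(v,w)\|_{L^4\cap L^\infty}\lesssim\varepsilon^2t^{-3/2}$. Combine this with $\|\partial z\|_{L^2(\mathcal I)}\lesssim\mathcal E$, or with Ladyzhenskaya's inequality $\|z\|_{L^4(\mathcal I)}\lesssim t^{1/2}\mathcal E$.

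*Type (III).* The low factors contribute $\varepsilon^4t^{-2}$, and (5.1) applies. ∎

### 5.3 The top-order equation

Fix $|a|=N$. Put $U=(V,\psi)=Z^au$, $P=p_a$ and $e=\sum_Ie[U^I]$.

Let $g^{\alpha\beta}=(g^{\beta\alpha})^T$ be the Hessian of $\mathcal L$ with respect to $\partial u$. Thus $2L:=g^{\alpha\beta}\partial_\beta U\cdot\partial_\alpha U$ equals

$$
\begin{aligned}
&|V_t|^2-|\nabla V|^2-\mathcal W''(\nabla Y)(\nabla V,\nabla V)+\rho|\psi_t|_h^2\\
&\quad-\sum_i\Big(|\{y^i,\psi\}+\{V^i,\phi\}|_h^2+2h(\{y^i,\phi\},\{V^i,\psi\})\Big).
\end{aligned}\tag{5.3}
$$

We claim that
$$\partial_\alpha(g^{\alpha\beta}\partial_\beta U)+(\nabla_yP,0)=R,\qquad \operatorname{div}_yV=D,\tag{5.4}$$
where
$$\|R\|_2+\|\partial D\|_2\lesssim\varepsilon\mathcal B,\qquad\|D\|_2\lesssim\varepsilon t^{-1/2}\mathcal E.\tag{5.5}$$

Indeed, the two components of $\partial_\alpha(g^{\alpha\beta}\partial_\beta U)$ are
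$$\Box V-\operatorname{div}(\mathcal W''\nabla V)-\{\psi^j,h_{jk}\{\phi^k,y\}\}-\{\phi^j,h_{jk}(\{\psi^k,y\}+\{\phi^k,V\})\},$$
$$\rho\,\partial_t(h\psi_t)-\{V^i,h\{y^i,\phi\}\}-\{y^i,h(\{V^i,\phi\}+\{y^i,\psi\})\}.$$
Compare these with (3.3), after multiplying its $\phi$ equation by $h$. They contain exactly its terms with second derivatives of $U$, and exactly its quadratic null terms involving $U$.

Terms in which a derivative falls on $h$ carry a factor $h'(\phi)=O(\phi)$ times $Q(\phi,\psi)$ or a bracket, so they are regular of type (II). Terms in which a derivative falls on $\mathcal W''$ are regular of type (III).

Thus $R$ is a sum of regular null terms and of terms $\{Z^bp,Z^{b'}Y\}$ with $|b|<N$ and $|b|+|b'|\le N$. Likewise, $D$ is a sum of brackets of two $Y$-fields, each of order less than $N$, with total order at most $N$. Lemma 8 now gives (5.5).

### 5.4 The multiplier

Define $X=\xi\partial_t+\eta\partial_r$ and $\kappa$ by
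$$\xi=1+\int_{-\infty}^{r-c_+t}\frac{ds}{\langle s\rangle^2},\qquad \eta=c_-\chi\,(1-\nu),\qquad \nu=\frac{\langle r-c_-t\rangle}{4t},\qquad\kappa=\frac{c_-\chi}{2r}.$$

On $\mathcal S'$ we have $\nu\le1/3$ and $0\le\xi-1\lesssim1/t$, and $\nu\approx\mu_z$ for slow $z$. It follows that, everywhere,
$$\xi-\eta/c_z\approx\mu_z,\qquad |XU+\kappa U|^2\lesssim e,\qquad|\partial X|\lesssim t^{-1}+\langle r-c_+t\rangle^{-2}.$$

The current $J^\alpha=g^{\alpha\beta}\partial_\beta U\cdot(XU+\kappa U)-X^\alpha L$ satisfies
$$\partial_\alpha J^\alpha=\big(R-(\nabla_yP,0)\big)\cdot(XU+\kappa U)+\mathcal K,\tag{5.6}$$
where
$$\mathcal K=g^{\alpha\beta}\partial_\beta U\cdot\big(\partial_\alpha X^\gamma\,\partial_\gamma U+U\partial_\alpha\kappa\big)+(2\kappa-\partial_\alpha X^\alpha)L-\tfrac12(Xg^{\alpha\beta})\partial_\beta U\cdot\partial_\alpha U.$$
By (5.5), the term with $R$ integrates to $O(\varepsilon\mathcal B\mathcal E)$. We treat the other terms in three steps.

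**Step 1: the constant-coefficient part.** In this step all constants depend only on $\rho$. Consider one component $z$, of speed $c$, with $L_0=\frac12Q(z,z)$. Its contribution to $J^0$ is
$$\tfrac12\Big(\xi-\frac\eta c\Big)(c^{-2}z_t^2+z_r^2)+\tfrac\xi2|\nabla_\theta z|^2+\frac{\eta}{2c^3}(z_t+cz_r)^2+c^{-2}\kappa zz_t .$$
The sum of the first three terms is comparable to $\mu_z|\partial z|^2+|\bar\partial z|^2$.

Write $\chi z_t=\chi(z_t+cz_r)-c\chi z_r$ and integrate the last term by parts. This gives
$$\Big|\int\kappa zz_t\Big|\lesssim t^{-1}\|z\|_2\|\bar\partial z\|_2+t^{-2}\|z\|_2^2,\qquad \frac d{dt}\big(t^{-2}\|z\|_2^2\big)\lesssim t^{-1}\!\int e[z].\tag{5.7}$$

The contribution of $\xi$ to $\mathcal K$ is
$$-\langle r-c_+t\rangle^{-2}\Big(\frac{c_+}2(c^{-2}z_t^2+|\nabla z|^2)+z_tz_r\Big)\le-c_0\langle r-c_+t\rangle^{-2}|\bar\partial z|^2\tag{5.8}$$
for some $c_0>0$, because $c\le c_+$.

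The contribution of $\eta$ and $\kappa$ is
$$c^{-2}(\eta_t+c\eta_r)z_tz_r-\frac{\eta_r}2\Big(\frac{(z_t+cz_r)^2}{c^2}-|\nabla_\theta z|^2\Big)-\frac\eta r|\nabla_\theta z|^2+\Big(2\kappa-\frac\eta r\Big)L_0+zQ(\kappa,z).$$
The first four terms are $O(t^{-1}e[z])$. This is clear where $\mu_z\approx1$. For slow $z$ in $\mathcal S$ it follows from
$$\eta_t+c\eta_r=c\nu/t,\qquad 2\kappa-\eta/r=c\nu/r.$$
The last term equals
$$\tfrac12\partial_t(c^{-2}\kappa_tz^2)-\tfrac12\operatorname{div}(z^2\nabla\kappa)+O(t^{-3}z^2),$$
and $\kappa_t=O(t^{-2})$.

We therefore set
$$E_a=\int J^0-\frac12\sum_I\int c_I^{-2}\kappa_t(U^I)^2+C_1t^{-2}\|U\|_2^2 .$$
By (5.7), for large $C_1=C_1(\rho)$ the constant-coefficient part of $E_a$ is comparable to $\int e$.

**Step 2: the variable coefficients.** In the polar frame, (5.3) reads
$$2L=\sum_IQ(U^I,U^I)+(h-I)_{jk}Q(\psi^j,\psi^k)+A_1(\nabla U,\nabla U)+A_2(\nabla_\theta U,\nabla U).$$
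The coefficients of $A_1$ are sums of terms $G\nabla_\theta u$ and $G(\nabla Y)^4$. Those of $A_2$ are sums of terms $G\nabla u$. Here $G$ is smooth in $(\phi,\nabla u,\omega)$.

To see the form of $A_1$, set $\nabla_\theta U=0$. Then
$$\{y^i,\psi\}=-(\omega^\perp+\nabla_\theta Y)^i\psi_r,\qquad\{V^i,\phi\}=V^i_r\nabla_\theta\phi,\qquad\{V^i,\psi\}=0.$$

By (4.2), $|h-I|+|A_1|+|A_2|\lesssim\varepsilon t^{-1/2}$ everywhere, and $|h-I|+|A_1|\lesssim\varepsilon t^{-1}$ off $\mathcal I$. Hence
$$\Theta:=(|h-I|+|A_1|)|\partial U|^2+|A_2||\nabla_\theta U||\partial U|$$
satisfies
$$\Theta\lesssim\varepsilon e,\qquad\int\big(t^{-1}+\langle r-c_+t\rangle^{-2}\big)\Theta\lesssim\varepsilon\mathcal B\mathcal E.\tag{5.9}$$
For the second bound we used $\langle r-c_+t\rangle\gtrsim t$ on $\mathcal I\cup\mathcal S$.

In particular, the variable-coefficient part of $J^0$ is $O(\varepsilon e)$. So for small $\varepsilon$ we have $E_a\approx\int e$, with constants depending only on $\rho$.

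The angular component of the covector $\partial_\alpha X^\gamma\partial_\gamma U$ is $(\eta/r)\nabla_\theta U$. Thus (5.9) controls the variable-coefficient terms of $\mathcal K$ that contain $\partial X$ or $\kappa L$. The term with $\partial\kappa$ is $O(\varepsilon t^{-5/2}|U||\partial U|)=O(\varepsilon e/t)$.

It remains to treat $Xg$. Note that $X\omega=0$. Off $\mathcal S$, (4.2) and (5.2) give
$$|Xh|+|X\nabla_\theta u|+|XA_1|\lesssim\frac\varepsilon t,\qquad |X\nabla u|+|XA_2|\lesssim\frac\varepsilon t+\frac{\varepsilon}{t^{1/2}\langle r-c_+t\rangle}.\tag{5.10}$$

In $\mathcal S$ every field satisfies $|Xv|\lesssim t^{-1}(|Zv|+\sigma_v|\partial v|)$. For slow fields this follows from (3.1), and for fast fields from $\sigma_v\approx t$. So in $\mathcal S$, low fields obey
$$|Xv|\lesssim\varepsilon t^{-3/2}\sigma_v^{1/2},\qquad |X\partial v|\lesssim\varepsilon t^{-3/2}.$$
Writing $\nabla_\theta u=r^{-1}\Omega u$, we obtain in $\mathcal S$
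$$|Xh|\lesssim\frac{\varepsilon\mu_\phi}t,\qquad|X\nabla_\theta u|+|XA_1|\lesssim\frac\varepsilon{t^2},\qquad|X\nabla u|+|XA_2|\lesssim\frac\varepsilon{t^{3/2}}.\tag{5.11}$$
Since $|\partial U|^2\lesssim te$, (5.10) and (5.11) show that the $Xg$ term integrates to $O(\varepsilon\mathcal B\mathcal E)$.

**Step 3: the pressure.** Put $W_0=XV+\kappa V$. We prove
$$\Big|\int\nabla_yP\cdot W_0\Big|\lesssim\varepsilon\mathcal B\mathcal E.\tag{5.12}$$

In polar form, $\operatorname{div}_yf=\mathbf n\cdot f_r+\mathbf m\cdot\nabla_\theta f$, with $\mathbf n=-(\nabla_\theta y)^\perp$ and $\mathbf m=y_r^\perp$. Therefore
$$
\begin{aligned}
\operatorname{div}_yW_0={}&XD+\kappa D-X\mathbf n\cdot V_r-X\mathbf m\cdot\nabla_\theta V\\
&+\xi_r\,\mathbf n\cdot V_t+\eta_r\,\mathbf n\cdot V_r+\frac\eta r\,\mathbf m\cdot\nabla_\theta V+\kappa_r\,\mathbf n\cdot V.
\end{aligned}
$$
The constraint $\operatorname{div}_yV=D$ gives $|\mathbf n\cdot V_r|+|\mathbf n\cdot V_t|\lesssim|D|+|\bar\partial V|$. Combining this with (5.5), (5.10) and (5.11) yields
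$$\|\operatorname{div}_yW_0\|_2\lesssim t^{1/2}\mathcal B,\qquad\|\operatorname{div}_yW_0\|_{L^2(\mathcal S')}\lesssim\mathcal B .$$

Let $W$ be the orthogonal projection of $W_0$ onto gradients in $L^2(dy)$, and recall that $dy=dx$. The div–curl identity in the variable $y$, applied to $W$ and to $\chi W$, gives
$$\|W\|_2\lesssim\mathcal E,\qquad\|\nabla W\|_2\lesssim t^{1/2}\mathcal B,\qquad\|\nabla W\|_{L^2(\mathcal S)}\lesssim\mathcal B.$$
Splitting into $\mathcal S$ and its complement, and using (5.1), we get
$$\int|\partial u||\partial U||\nabla W|\lesssim\varepsilon\mathcal B\mathcal E.\tag{5.13}$$

We may replace $W_0$ by $W$ in (5.12). By (5.4),
$$\nabla_yP=-\Box V+\operatorname{div}\mathbf G+R_V,\qquad|\mathbf G|\lesssim|\nabla u||\nabla U|,$$
where $R_V$ is the $V$ component of $R$. By (5.5) and (5.13), it remains only to bound $\int\Box V\cdot W$.

Approximating $W$ in $H^1$, we may compute with $W=\nabla_y\zeta$, $\zeta\in C_c^\infty$. Applying $\Box$ to $[y,V]=D$ gives
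$$\int\Box V\cdot W=-\int\zeta\,\Box D+\int\zeta\,[\Box Y,V]+2\int\zeta\,[\partial_\alpha Y,\partial^\alpha V],$$
where $\partial^\alpha=(\partial_t,-\nabla)$.

By (3.5) and Lemma 8, both $\Box D$ and $[\Box Y,V]$ are divergences of vectors with $L^2$ norm $O(\varepsilon\mathcal B)$. So the first two integrals are $O(\varepsilon\mathcal B\mathcal E)$.

For the third, put $f=\partial_\alpha Y$ and $k=\partial^\alpha V$. Differentiating $\det\nabla y=1$ gives $\operatorname{div}_yf=0$. Brackets are invariant under $x\mapsto y$, so $[f,k]=-\partial_{y^i}f^j\,\partial_{y^j}k^i$. Two integrations by parts give
$$\int\zeta\,[f,k]=-\int\big(f^jk^i\,\partial_{y^i}W^j+(W\cdot f)\operatorname{div}_yk\big).$$
The first term is controlled by (5.13). In the second, $\operatorname{div}_yk=\partial^\alpha D-[\partial^\alpha Y,V]$, and $f\,[\partial^\alpha Y,V]$ is a sum of regular terms of type (II). Lemma 8 and (5.5) complete the proof of (5.12).

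### 5.5 Proof of Proposition 7

For a field $z$ of order less than $N$, use the constant-coefficient energy identity with the multiplier $\xi\partial_t$. Use it once as defined and once with $c_+$ replaced by $c_z$. By (5.8), these two identities produce the required fluxes. By Lemma 8, their source terms are $O(\varepsilon\mathcal B\mathcal E)$.

Let $E$ be the sum of these energies, the corresponding terms $t^{-2}\|z\|_2^2$, and all the $E_a$. Then $E\approx\mathcal E^2$ and
$$E'+c_0\mathcal F^2\le C_0t^{-1}E+C_N\,\varepsilon\,\mathcal B\mathcal E .$$
The constants $c_0$, $C_0$ and those in $E\approx\mathcal E^2$ depend only on $\rho$, because Step 1 treats each field separately.

Since $\mathcal B\mathcal E\lesssim t^{-1}\mathcal E^2+\mathcal F^2$, for small $\varepsilon$ we get $E'\le(C_0+1)E/t$. Take $A=(C_0+1)/2$. ∎

## 6. Descent and proof of Theorem 1

Put $J=\lceil10(A+2)\rceil$ and $N=8J+12$. This choice is possible because $A$ does not depend on $N$.

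**Initial bounds.** The equations in the proof of Proposition 3 give $\|Z^{\le N+1}u(1)\|_2+\|n_{N-1}(1)\|_2\lesssim\varepsilon_0$. Then (3.4), with the Hölder and Sobolev inequalities, gives $\|n_{N-1}(1)\|_{6/5}\lesssim\varepsilon_0$.

For $|a|\le N-1$, the function $\partial_tZ^au(1)$ is a combination of terms $\Lambda^bu_1$, $\Delta Z^bu$ and $\Box Z^bu$. Since $\langle x\rangle^{-1}L^2\subset L^{6/5}\subset\dot H^{-2/3}$, we obtain
$$\mathcal E(1)+f_{N-1}(1)\lesssim\varepsilon_0.$$

**A crude bound.** Assume (4.5). Proposition 7 gives $\mathcal E\lesssim\varepsilon_0t^A$.

In a null term of order $N-1$, put the highest factor in $L^2$ and one other factor in $L^3$. By (3.4) and (4.7), $\|n_{N-1}\|_{6/5}\lesssim\varepsilon t\mathcal E$. Also $\|\sigma_z\partial^2z\|_2\lesssim t^{3/2}\mathcal E$ for fields of order less than $N$. The linear energy estimate in $\dot H^{-2/3}$ therefore yields
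$$f_{N-1}(t)\lesssim\varepsilon_0t^{A+2}.$$

**Descent.** For $k+4\le N-1$, the linear energy estimates, (4.1) and (4.6) give
$$f_k(t)\lesssim\varepsilon_0+\varepsilon\int_1^ts^{-9/8}f_{k+4}(s)\,ds+\varepsilon t^{-1/8}f_{k+4}(t).$$
Consequently, for $\alpha\ge0$,
$$f_{k+4}\lesssim\varepsilon_0t^\alpha\quad\Longrightarrow\quad f_k\lesssim\varepsilon_0t^{\max(\alpha-1/10,\,0)}.$$
Since $N-1-4J=N/2+5$, after $J$ steps we obtain $f_{N/2+5}\le C_2\varepsilon_0$, with $C_2$ independent of $\varepsilon$ and $T$.

**Conclusion.** Take $\varepsilon=2C_2\varepsilon_0$. Then (4.5) is strictly improved. Continuity, (4.2) and the criterion in Proposition 3 give a global solution with the stated bounds.

By (4.6), $\|\Box u\|_{H^{N/2}}\lesssim\varepsilon_0^2t^{-9/8}$. Duhamel's formula gives $u^+$ and the rate $t^{-1/8}$. Finally, $\operatorname{div}Y=-\{Y^1,Y^2\}$ and its first derivatives tend to zero in $L^2$, so the free wave $\operatorname{div}Y^+$ vanishes. ∎

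## 7. Proof of Theorem 2

**Reduction.** By uniqueness, equivariant data with constant director produce an equivariant solution with constant director. An area-preserving diffeomorphism that commutes with rotations preserves every circle about the origin. Hence $y=e^{i\vartheta(t,r)}x$.

Put $v=r\vartheta_t$, $\gamma=r\vartheta_r$ and $\tau=\gamma\Phi'(\gamma^2)$. Then $|F|^2=2+\gamma^2$, and $\tau$ is the shear stress. Averaging the angular component of (1.1) over circles removes the pressure and gives
$$v_t=\tau_r+2\tau/r,\qquad\gamma_t=v_r-v/r .$$

For small $\gamma$, let $c=\sqrt{\tau'(\gamma)}$ and $\Gamma=\int_0^\gamma c$. With $k=3\Phi''(0)\ne0$,
$$c=1+\tfrac k2\Gamma^2+O(\Gamma^4),\qquad c':=\frac{dc}{d\Gamma}=k\Gamma+O(\Gamma^3),\qquad\tau=\Gamma+O(\Gamma^3).$$
Set $w_\pm=\frac12(\Gamma\mp v)$ and $D_\pm=\partial_t\pm c\,\partial_r$. Then
$$D_\pm w_\pm=s_\pm:=-\frac{cv\pm2\tau}{2r},\qquad s_+=-\frac{w_++3w_-+O(|w|^3)}{2r}.$$

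**Data.** Fix a nonzero $g\in C_c^\infty(0,1)$. Choose $\lambda\in(0,1)$ with $b:=-kg(\lambda)g'(\lambda)>0$. Translate time so that the initial time is a large constant $R$, and prescribe
$$w_-=0,\qquad w_+=\varepsilon r^{-1/2}g(r-R).$$
Recover $\vartheta=-\int_r^\infty\gamma(s)\,ds/s$. This is constant near $r=0$, so the data are smooth. They are compatible, supported in $\{r\le R+1\}$, and of size $O(\varepsilon)$ for fixed $R$.

Suppose that a smooth equivariant solution exists up to $T=Re^{5/(b\varepsilon^2)}$. Below, constants depend only on $g$, $\lambda$ and $\Phi$.

**Amplitude bounds.** By finite propagation speed for the reduced system, the solution vanishes for $r\ge t+1$. Let $\mathcal C$ be the $D_+$ characteristic starting at $r=R+\lambda$. Let $\Sigma$ be the strip between $\mathcal C$ and $r=t+1$, for $R\le t\le T$.

Assume, as a bootstrap, that $|w_+|+|w_-|\le2\|g\|_\infty\varepsilon t^{-1/2}$ on $\Sigma$. Then $c-1=O(\varepsilon^2/t)$. Since $\varepsilon^2\log(T/R)=5/b$, we have $|r-t|\lesssim1$ on $\Sigma$.

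A backward $D_-$ characteristic in $\Sigma$ reaches $r=t+1$ or $t=R$ in time $O(1)$, and $w_-$ vanishes there. Hence
$$w_-=O(\varepsilon t^{-3/2}),\qquad D_+(r^{1/2}w_+)=O(\varepsilon t^{-2}).$$
So $r^{1/2}w_+$ changes by $O(\varepsilon/R)$ along each outgoing characteristic. For large $R$ this closes the bootstrap. On $\mathcal C$ it also gives
$$c'=k\varepsilon t^{-1/2}\big(g(\lambda)+O(1/R)\big).\tag{7.1}$$

**A Riccati equation.** Let $\zeta=(rc)^{1/2}\partial_rw_+$. Differentiate $D_+w_+=s_+$ in $r$, and use
$$2c\,\partial_rw_-=D_+w_--s_-=D_+\Gamma-s_+-s_- .$$
The result is
$$D_+\zeta=-\frac{c'}{(rc)^{1/2}}\zeta^2+\Big(\frac{c'(s_++s_-)}{2c}+\frac c{2r}+\frac{\partial s_+}{\partial w_+}\Big)\zeta-\frac{(rc)^{1/2}s_+}r+\frac{\beta(w_+,w_-)}{r^{1/2}}(D_+w_--s_-),$$
where $\beta=\frac12c^{-1/2}r\,\partial s_+/\partial w_-$ is a smooth function of $(w_+,w_-)$.

The coefficient of $\zeta$ is $O(\varepsilon^2t^{-2})$. The source terms containing $s_\pm$ are $O(\varepsilon t^{-2})$. To remove the term with $D_+w_-$, put
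$$H=r^{-1/2}\int_0^{w_-}\beta(w_+,s)\,ds.$$
Then $H=O(\varepsilon t^{-2})$ and $D_+H=r^{-1/2}\beta\,D_+w_-+O(\varepsilon t^{-3})$.

Along $\mathcal C$ let $q=(\zeta-H)/(\varepsilon g'(\lambda))$. By (7.1), for large $R$,
$$q'\ge\frac{b\varepsilon^2}{2t}q^2-\frac C{t^2}(1+|q|),\qquad q(R)\ge\frac34 .$$
While $q\ge\frac12$, the function $\tilde q=q\,e^{3C(1/R-1/t)}$ satisfies $\tilde q'\ge b\varepsilon^2\tilde q^{\,2}/(3t)$. For large $R$ this keeps $q>\frac12$. Therefore
$$0<\frac1{\tilde q(T)}\le\frac43-\frac{b\varepsilon^2}3\log\frac TR=-\frac13,$$
a contradiction. Since $R$ is fixed, $T\le e^{K/\varepsilon^2}$ for $K=6/b$ and small $\varepsilon$. ∎
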